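# The sharp Cwikel–Lieb–Rozenblum constant near the critical order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the best constant in the Cwikel–Lieb–Rozenblum inequality for $(-\Delta)^s$ on $\mathbb R^d$, in every dimension, for all $s$ in an interval $(s_d,d/2)$. It equals the constant given by the sharp Sobolev inequality. We also prove that the planar Lieb–Thirring constant satisfies $\gamma L_{\gamma,2}\to1/(4\pi e)$ as $\gamma\to0$, which solves a problem of Baur.

## 1. Results

Let $0<s<d/2$ and $q=d/(2s)$. The Cwikel–Lieb–Rozenblum (CLR) inequality bounds the number of negative eigenvalues:
$$N_-\big((-\Delta)^s-V\big)\le L_{0,d,s}\int_{\mathbb R^d}V_+^q\,dx .$$
Finding the best constant $L_{0,d,s}$ is a problem from the 1970s. Let $S_{d,s}$ be the best constant in $\|(-\Delta)^{s/2}u\|_2^2\ge S_{d,s}\|u\|_{2d/(d-2s)}^2$, computed by Lieb [14]. Potentials with one bound state give $L_{0,d,s}\ge S_{d,s}^{-q}$.

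**Previous results.**

- Upper bounds are due to Cwikel, Lieb, Rozenblum and Daubechies (see [3]), to Frank [3], and to Hundertmark, Kunstmann, Ried and Vugalter [9]. The ratio of Frank's bound to $S_{d,s}^{-q}$ tends to $1$ as $2s\to d$.
- For $s=1$ and $d\ge7$, the lower bound is not sharp [7].
- The problem restricted to two bound states has the constant $S_{d,s}^{-q}$. See [6] for $s=1$ and Li and Zeng [13] for $s<1$. The constants of rank $n\ge3$ are not determined in [13].

To my knowledge, $L_{0,d,s}$ was not known for any pair $(d,s)$. The review [4] notes that no sharp Lieb–Thirring constant seems to be known for $s<1$. The recent solution of the one-dimensional Lieb–Thirring conjecture [15, 16] concerns $s=1$ and positive moments.

**Theorem 1.** *For every $d\ge1$ there is $\varepsilon_d>0$ such that*
$$L_{0,d,s}=S_{d,s}^{-d/(2s)}\qquad\text{whenever }0<d-2s<\varepsilon_d .$$
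*More precisely, for $0\le V\in L^q$, $V\ne0$, the $n$-th eigenvalue $\mu_n(V)$ of $V^{1/2}(-\Delta)^{-s}V^{1/2}$ satisfies*
$$n\,\mu_n(V)^q\le S_{d,s}^{-q}\int V^q\,dx .$$
*The constant is optimal for each $n$, and the inequality is strict for $n\ge2$.*

The second result concerns the ordinary Laplacian in the plane. Let $L_{\gamma,2}$ be the best constant in $\operatorname{Tr}(-\Delta-V)_-^\gamma\le L_{\gamma,2}\int_{\mathbb R^2}V_+^{1+\gamma}$, and let $L^{(1)}_{\gamma,2}$ be its analogue for the lowest eigenvalue. Baur [1] proved that, as $\gamma\to0$,
$$L^{(1)}_{\gamma,2}=\frac1{4\pi e}\Big(\frac1\gamma+\log\frac1\gamma+O(1)\Big),\qquad L_{\gamma,2}\le\frac{1+o(1)}{4\pi\gamma}.$$
He stated closing the gap of a factor $e$ as an open problem.

**Theorem 2.** *For every $\gamma>0$, with $K_0$ the modified Bessel function,*
$$L_{\gamma,2}\le\frac1{2\pi}\Big(\frac{\log2}4\Big)^\gamma\frac{(1+\gamma)^{2+2\gamma}}{\gamma^{2\gamma}}\ \sup_{r>0}r^{2\gamma}K_0(r).$$
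*Consequently $\gamma L_{\gamma,2}\to1/(4\pi e)$ and $L_{\gamma,2}/L^{(1)}_{\gamma,2}=1+O(\gamma\log\frac1\gamma)$ as $\gamma\to0$.*

I do not compute $\varepsilon_d$, and Theorem 1 makes no claim about $s=1$. Theorem 2 does not prove the conjectured identity $L_{\gamma,2}=L_{\gamma,2}^{(1)}$.

**The idea.** Chen, Deng, Guo and Wang [2], following [8, 5], compare finite-rank fractional Lieb–Thirring constants by placing two copies of an optimizer far apart. They weigh the nonlinear gain from the overlap against the effect of the Gram matrix of the copies. In their regime the gain wins.

We make the same comparison in a regime where the Gram matrix wins. The overlap of two copies splits an eigenvalue at first order, and whatever is pushed above the threshold is wasted in an eigenvalue count. To obtain an upper bound, we decompose an arbitrary potential into near-optimal bubbles and a remainder. We then carry out the comparison uniformly in the number, positions and scales of the bubbles.

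## 2. Setting

Put $\varepsilon=d-2s$. The sharp Hardy–Littlewood–Sobolev constant [14] for the kernel $|x-y|^{-\varepsilon}$ on $L^{2d/(2d-\varepsilon)}$ is
$$C_\varepsilon=\pi^{\varepsilon/2}\frac{\Gamma((d-\varepsilon)/2)}{\Gamma(d-\varepsilon/2)}\Big(\frac{\Gamma(d/2)}{\Gamma(d)}\Big)^{-1+\varepsilon/d},$$
which tends to $1$ as $\varepsilon\to0$. By duality, $K(x,y)=C_\varepsilon^{-1}|x-y|^{-\varepsilon}$ is the kernel of $S_{d,s}(-\Delta)^{-s}$.

Fix a Borel function $0\le V\in L^q$ and put $d\nu=V^qdx$. Let $N$ be the number of eigenvalues $\ge1$ of the compact operator $V^{1/2}KV^{1/2}$, and let $H=\operatorname{Tr}(V^{1/2}KV^{1/2}-1)_+$. We shall prove that, for $\varepsilon<\varepsilon_d$,
$$N+\tfrac12H\le\nu(\mathbb R^d).\tag{1}$$

This implies Theorem 1. Apply (1) to $V/(S_{d,s}\mu_n(V))$ and use the Birman–Schwinger principle. The top eigenvalue is simple because $K>0$, so $H>0$ when $n\ge2$. Optimality follows by adding $n$ distant translates of an optimal potential for $n=1$ and testing with the translated Sobolev optimizers.

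**Conventions.** Hilbert spaces are real, and $(v\otimes\xi)w=\langle\xi,w\rangle v$. For operators, $\|\cdot\|_2$ and $\|\cdot\|_1$ are the Hilbert–Schmidt and trace norms. The constants $c,C$, and those implied by $\lesssim$ and $O(\cdot)$, depend only on $d$. A small $\delta=\delta(d)>0$ is fixed first. The symbol $o(1)$ denotes a quantity that then tends to zero with $\varepsilon$, uniformly in $V$ and in all indices. We may assume $o(1)\le\delta$.

### Cones

Let $\ell(x,y)=\varepsilon\log|x-y|$. We call the last coordinate in $\mathbb U=\mathbb R^d\times\mathbb R$ the *level*. For $z=(a,t)$ and $z'=(a',t')$ put
$$z\vee z'=\max\{t,t',\ell(a,a')\},\qquad D(z,z')=2(z\vee z')-t-t'.$$
We use the following facts freely:

- $\ell$ satisfies the ultrametric inequality up to an additive $\varepsilon$.
- $D$ satisfies the triangle inequality up to an additive $2\varepsilon$.
- $|t-t'|\le D(z,z')$ and $z\vee z'\le t+D(z,z')$.

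Define
$$\Gamma_x=\{(y,u):\ell(x,y)<u\},\qquad dm=\kappa\,\frac{e^{-u}\,dy\,du}{|B(0,e^{u/\varepsilon})|}.$$
The levels $du$ of $\Gamma_x$ have measure $\kappa e^{-u}du$. The cones $\Gamma_x$ and $\Gamma_{x'}$ are disjoint at levels $u\le\ell(x,x')-\varepsilon$. At level $u$ they differ by a fraction $\lesssim e^{(\ell(x,x')-u)/\varepsilon}$. By scaling we can therefore choose $\kappa=1+o(1)$ so that
$$m(\Gamma_x\cap\Gamma_{x'})=K(x,x').$$
This is a decomposition of Fefferman–de la Llave type.

For $z=(a,t)$, let $\xi_z$ be the $L^2(m)$-normalized indicator of $\Gamma(z)=\Gamma_a\cap\{u>t\}$. Let $\xi_z^R$ be that of $\Gamma_a\cap\{t<u<t+R\}$.

Define $\Phi:L^2(\mathbb U,m)\to L^2(\mathbb R^d)$ and related operators by
$$\Phi w(x)=V(x)^{1/2}\int_{\Gamma_x}w\,dm,\qquad\Phi_S=1_S\Phi,\qquad A=\Phi^*\Phi,\qquad Q=1_{[1,\infty)}(A).$$
Then $\Phi\Phi^*=V^{1/2}KV^{1/2}$, so
$$N+H=\|\Phi Q\|_2^2.\tag{2}$$
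We ignore points where $V=0$. For the others put
$$t(x)=-(q-1)\log V(x),\qquad\hat x=(x,t(x)).$$
Then $V\,dx=e^{t(x)}d\nu$ and $d\nu=e^{-d\,t(x)/\varepsilon}dx$. In the spirit of Cwikel's argument, split $\Phi=\Phi^\uparrow+\Phi^\downarrow$ according to whether $u>t(x)$ or $u\le t(x)$.

**Lemma 3.**

(a) $\|\Phi_S\|^2\le\nu(S)^{1/q}$ and $\|\Phi_S^\uparrow\|_2^2=\kappa\nu(S)$.

(b) $\|\Phi^\downarrow\|^2\lesssim\varepsilon$, even if its kernel is multiplied by $e^{2(t(x)-u)}$.

(c) $\|\Phi^\downarrow_S\Phi_{S'}^*\|_2^2\lesssim\varepsilon(\nu(S)+\nu(S'))$.

*Proof.* The first part of (a) follows from the sharp Hardy–Littlewood–Sobolev and Hölder inequalities. The second is immediate.

For (b), apply Cauchy–Schwarz on $\Gamma_x$ with the weight $|B(0,e^{u/\varepsilon})|$ and integrate in $x$. The squared norm is at most
$$C\sup_xV(x)\int_{-\infty}^{t(x)}e^{4(t(x)-u)}e^{(d/\varepsilon-1)u}\,du\lesssim\varepsilon .$$

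In (c), the term with $\Phi^\uparrow_{S'}$ is covered by (a) and (b). For the other term, by symmetry it suffices to integrate over pairs $x,y\in S\cup S'$ with $V(y)\le V(x)$. Put $r=e^{t(x)/\varepsilon}$. The two lower cones meet in measure at most $\kappa((|x-y|/2)^{-\varepsilon}-r^{-\varepsilon})_+$. The square of this has $y$-integral $\lesssim\varepsilon^2r^{d-2\varepsilon}$, and $V(x)^2r^{d-2\varepsilon}=V(x)^q$. ∎

The next lemma is the basic two-copy estimate.

**Lemma 4.** *Let $T\ge0$ be compact. Let $(e_i)$ and $(f_i)$ be orthonormal families with $e_i\perp f_i$ for each $i$. If $\alpha_i=\langle e_i,Te_i\rangle>0$ and $y_i=\langle e_i,Tf_i\rangle$, then*
$$\sum_i(\alpha_i+y_i^2/\alpha_i-1)_+\le2\operatorname{Tr}(T-1)_+ .$$

*Proof.* Positivity gives $\langle f_i,Tf_i\rangle\ge y_i^2/\alpha_i$. So some unit vector $h_i\in\operatorname{span}(e_i,f_i)$ has $\langle h_i,Th_i\rangle\ge\alpha_i+y_i^2/\alpha_i$. The claim follows from $\sum h_i\otimes h_i\le2$. ∎

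## 3. Bubbles

Call $z\in\mathbb U$ a *centre* if
$$\nu\{D(\hat x,z)\le\delta\}\ge1-\delta,\qquad\nu\{D(\hat x,z)\le10\}\le1+\delta .$$
Choose a maximal family of centres $z_i=(a_i,t_i)$ with mutual distances $D_{ik}>3\delta$. It is finite and possibly empty. The two mass conditions force $D_{ik}>9$. Put $D_i=\min_{k\ne i}D_{ik}$, with $\min\emptyset=\infty$, and
$$\rho_i(x)=D(\hat x,z_i),\qquad j_i(x)=\max\{t_i,\ell(x,a_i)\},\qquad\sigma_i(x)=(t(x)-j_i(x))_+ .$$
Then
$$\rho_i=2j_i+2\sigma_i-t(x)-t_i.\tag{3}$$
The *core* of bubble $i$ is $\{\rho_i\le1\}$, and its *inner core* is $\{\rho_i\le\delta\}$.

Two bubbles are in the same *slab* if $\lfloor t_i\rfloor=\lfloor t_k\rfloor$. Set
$$T_i=\min\{\ell(a_i,a_k):k\ne i\text{ in the same slab}\}-1,\qquad b_i=e^{t_i-T_i},$$
$$\Omega_i=\{\ell(x,a_i)<T_i\},\qquad\Omega_i^*=\{\ell(x,a_i)<T_i+\tfrac12\}.$$
Since $D_{ik}>9$, we have $T_i>t_i+3$. Within one slab the sets $\Omega_i^*$ are disjoint. Hence
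$$\sum_{i:\,x\in\Omega_i^*}e^{-|u-t_i|/4}\lesssim1\qquad\text{for all }x,u.\tag{4}$$

For every fixed $M$, uniformly in $n\ge0$,
$$\int_{\sigma_i\ge1,\ n\le\rho_i<n+1}e^{M\sigma_i}\,d\nu=o(1).\tag{5}$$
Indeed, where $\sigma_i>0$ we have $j_i=t_i+\rho_i-\sigma_i$ and
$$d\nu=e^{-d\sigma_i/\varepsilon}\max\{e^{t_i/\varepsilon},|x-a_i|\}^{-d}dx.$$
On the part with $k\le\sigma_i<k+1$, the function $j_i$ ranges over an interval of length $2$. This part therefore has measure $\lesssim\varepsilon^{-1}e^{-dk/\varepsilon}$, and (5) follows by summing over $k\ge1$.

We now attach tails to the cores. Let $R_\varepsilon=\log\log(1/\varepsilon)$ and
$$\mathcal T_i=\{x\in\Omega_i:\sigma_i>1+\rho_i/4\},\qquad\mathcal G_i=\{x\in\Omega_i\setminus\mathcal T_i:1<\rho_i\le R_\varepsilon\}.$$
Bubble $i$ *claims* $\mathcal T_i$, and it also claims $\mathcal G_i$ if $\nu(\mathcal G_i)\le\sqrt\varepsilon$. Each claimed point outside all cores is put in the *tail* of the first bubble that claims it.

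Let $S_i\subset\Omega_i$ be the union of the core and the tail. Let $B$ be the complement of the disjoint sets $S_i$. By (5) and the choice of $R_\varepsilon$,
$$\int_{\text{tail of }i}e^{M\rho_i}\,d\nu=o(1)\qquad\text{for every fixed }M.\tag{6}$$

Write $\Phi_i=\Phi_{S_i}$, and define $M_i$ by
$$\Phi_i=v_i\otimes\xi_{z_i}+M_i,\qquad v_i=(\kappa e^{-t_i}V)^{1/2}1_{S_i}.$$
Let $W_i$ be multiplication by $e^{D(\cdot,z_i)}$ on $\mathbb U$, and let $\chi_i=1_{\{u>T_i\}}$.

**Lemma 5.**

(a) $\|v_i\|^2=1+O(\delta)$ and $\|M_i\|\lesssim\sqrt\delta$.

(b) $\|\Phi_i^\downarrow W_i\|+\|M_i1_{\{D(\cdot,z_i)>5\}}W_i\|=o(1)$. In particular, $\|M_iW_i\|\lesssim1$.

(c) $\|\Phi_i\chi_i\|_2^2\lesssim b_i$ and $\|M_i\chi_i\|_2^2+\|\Phi_i^\downarrow\chi_i\|_2^2\le o(1)b_i$.

*Proof.* We have $\|v_i\|^2=\kappa\int_{S_i}e^{t(x)-t_i}d\nu=1+O(\delta)$.

On $\Gamma_x$ we have $W_i\lesssim e^{\rho_i(x)+|u-t(x)|}$. Thus Lemma 3(b) bounds $\Phi_i^\downarrow W_i$ on the core, and also on the tail at levels $u<t(x)-\rho_i(x)$. The remaining piece has squared Hilbert–Schmidt norm $\lesssim\int_{\rm tail}e^{5\rho_i}d\nu=o(1)$.

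The operator $M_i-\Phi_i^\downarrow$ has rows $V(x)^{1/2}(1_{\Gamma(\hat x)}-1_{\Gamma(z_i)})$. Such a row is supported at levels $u>t_i-\rho_i$, and on its support $D(\cdot,z_i)\le|u-t_i|+2\rho_i+2\varepsilon$. At levels $u>t_i+\rho_i$ it occupies a fraction $\lesssim e^{-(u-t_i-\rho_i)/\varepsilon}$ of a cone. The contributions to squared Hilbert–Schmidt norms are therefore as follows.

- The inner core contributes $O(\delta)$. So does the rest of the core, whose mass is at most $2\delta$.
- Core rows at levels $u\le t_i+2$ are supported in $\{D(\cdot,z_i)\le5\}$. At higher levels they contribute $o(1)$, even with the weight $W_i$. Above $T_i$ they contribute $o(1)b_i$ without the weight.
- Tail rows contribute $\lesssim\int_{\rm tail}e^{C\rho_i}d\nu=o(1)$, even with the weight.

This proves (a) and (b).

For (c), note that above level $T_i$ the rows in a set $S$ contribute $\lesssim b_i\int_Se^{\rho_i}d\nu$ to each of the three squared norms. Now use (6), the second item above, and the fact that core rows of $\Phi_i^\downarrow$ vanish above $T_i$. ∎

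From now on $\mu_i=\|\Phi_i\|^2$. Let $g_i\ge0$ and $u_i$ be unit top singular vectors of $\Phi_i$, so that
$$\Phi_i=\sqrt{\mu_i}\,g_i\otimes u_i+J_i,\qquad J_i=p_i\Phi_i,\qquad p_i=1-g_i\otimes g_i .$$
Lemma 5(a) gives
$$|\mu_i-1|+\|g_i-v_i\|+\|J_i\|\lesssim\sqrt\delta.\tag{7}$$
Define the *loss*
$$\mathcal L=H+\sum_i\mu_i\|(1-Q)u_i\|^2+\int_B\|(1-Q)\xi_{\hat x}\|^2\,d\nu(x).$$
Our goal is the inequality $N+\mathcal L\le\nu(\mathbb R^d)+o(1)\mathcal L$.

## 4. The loss controls the remainder

**Proposition 6.** *For small $\varepsilon$, we have $\nu(B)\le C(d,\delta)\,\mathcal L$.*

*Proof.* For $z=(a,t)$, write $y\prec z$ if $\hat y\vee z=t$. The *flow* into $z$ from a set $S$ is
$$\int_{y\in S,\ y\prec z}e^{-D(\hat y,z)}d\nu=e^{-t}\int_{y\in S,\ y\prec z}V\,dy.$$
Let $F(z)$ be the total flow, and put
$$E(z)=\int_{\hat y\vee z\le t+20}e^{-D(\hat y,z)}d\nu\ \ge F(z).$$
Let $\theta=c_0\delta^2$, with $c_0=c_0(d)$ small. The overlap properties of cones allow us to fix $R=R(\theta)\ge30$ such that, for small $\varepsilon$,
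$$\|\Phi\xi_z^R\|^2\ge(1-\theta)E(z)\qquad\text{for all }z.\tag{8}$$

Call $x\in B$ *quiet* if $\|(1-Q)\xi_{\hat x}\|\le\theta^2$. The set $B'$ of other points of $B$ satisfies $\nu(B')\le\theta^{-4}\mathcal L$.

**Step 1: the flow above a quiet point.** Let $x$ be quiet and put $z=(x,t(x)+2\theta)$. Let $\eta=\xi_{\hat x}^\theta$ and $\lambda=\langle\eta,\xi_{\hat x}\rangle=(1-e^{-\theta})^{1/2}$. Since $Q\le A$,
$$\lambda-\theta^2\le\|Q\eta\|\le\|\Phi^\uparrow\eta\|+o(1)\le\lambda\big(\kappa e^{2\theta}F(z)\big)^{1/2}+o(1).$$
The last step uses that $\Phi^\uparrow\eta$ is supported in $\{y\prec z\}$. Hence
$$F(z)\ge1-C\theta.\tag{9}$$

**Step 2: reduction to a net.** Take a maximal family of quiet points whose lifts $\hat x$ have mutual distances greater than $4R$. Let $Z$ be the set of the corresponding points $z$. The bounds below apply to every finite separated family, so $Z$ is finite.

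Partition the quiet points into $\#Z$ sets $S$, each within distance $4R$ of one lift. The functions $V^{1/2}1_S$ are orthogonal, and their Rayleigh quotients for $\Phi\Phi^*$ are $\gtrsim e^{-8R}\nu(S)$. Therefore
$$\nu(B\setminus B')\lesssim e^{8R}(\#Z+H).$$
It remains to bound $\#Z$.

The vectors $\xi_z^R$, $z\in Z$, have disjoint supports. By (8), at most $H/\theta$ points of $Z$ have $E(z)>1+3\theta$. Discard these. For the others, (9) gives $E(z)-F(z)\lesssim\theta$.

**Step 3: some flow comes from lower levels.** Let $z=(x,t)$ be a remaining point. Suppose that the flow from $\{t(y)<t-\delta/4\}$ is at most $e^{-10}\delta/4$. Then the set $\{y\prec z,\ t(y)\ge t-\delta/4\}$ has mass between $1-\delta$ and $1+\delta/2$. The rest of $\{D(\hat y,z)\le10\}$ has mass at most $\delta/4+C\theta$. So $z$ is a centre. By maximality it is within $3\delta$ of some $z_i$, and then $x$ lies in a core. This contradicts $x\in B$.

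Thus the flow from $\{t(y)<t-\delta/4\}$ is $\gtrsim\delta$. We next estimate the flow from the sets $S_i$.

- Suppose $z_i\vee z\le t+19$. By (6), the flow from $S_i$ is $\lesssim e^{-D(z_i,z)}$. This is comparable to the contribution of the inner core to $E(z)$. The sum over these $i$ is therefore at most $C\theta$ plus $C$ times the flow from inner cores.
- Suppose $z_i\vee z>t+19$. Then only tail points of $S_i$ can satisfy $y\prec z$, and if one does, then $x\in\Omega_i^*$. By (6) and (4), these $i$ contribute $o(1)$ in total.

Consequently one of the following holds:

1. The flow from $B'$ is $\gtrsim\delta$.
2. The combined flow from inner cores and from quiet points with $t(y)<t-\delta/4$ is $\gtrsim\delta$.

For a given $y$, the points $z\in Z$ with $y\prec z$ have levels at least $1$ apart. Summing a geometric series shows that the first case occurs for $\lesssim\nu(B')/\delta$ points. Let $Z'$ be the set of points in the second case.

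**Step 4: the second case contributes to $H$.** Define a measure on points $\zeta=(b,u)\in\mathbb U$ by
$$d\varpi(\zeta)=e^u\,1_{\{F(\zeta)\ge1/4\}}\Big(\int_{y\prec\zeta,\ t(y)>u-1/2}V\,dy\Big)dm(\zeta).$$
It satisfies $d\varpi\le4e^{2u}F(\zeta)^2dm$. For $z=(x,t)\in Z'$ let $U_z^0=\{u<t,\ \ell(b,x)\le t+1\}$. We claim that
$$\delta^2\lesssim e^{-t}\varpi(U_z^0)\lesssim1.\tag{10}$$

The upper bound follows from Fubini's theorem and $E(z)\le2$.

For the lower bound, let $y\prec z$ be one of the sources in case 2. Then $F(y,t(y)+h)\ge1/2$, with $h=2\theta$ for a quiet point and $h=3\delta$ for an inner core point. So $F\ge1/4$ on all but a fraction $o(1)$ of $\Gamma_y$ at each level between $t(y)+h+\theta$ and $t(y)+1/2$. An interval of these levels of length $\gtrsim\delta$ lies below $t$. For inner core points this holds because $x$ is outside the core, which gives $t-t(y)\ge1/2$. Integrating in $y$ proves (10).

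Assign each $\zeta$ to the lowest $z\in Z'$ with $\zeta\in U_z^0$. This gives disjoint sets $U_z\subset U_z^0$. The points $z$ competing for one $\zeta$ have levels at least $1$ apart. Hence the numbers $\varphi_z=e^{-t}\varpi(U_z)$ satisfy
$$\varphi_z\lesssim1,\qquad\sum_z\varphi_z\gtrsim\delta^2\,\#Z'.$$
On $U_z$ we have $(A\xi_z^R)(\zeta)\gtrsim e^{-t/2}e^uF(\zeta)$. Therefore $y_z:=\|1_{U_z}A\xi_z^R\|$ satisfies $y_z^2\gtrsim\varphi_z$.

Apply Lemma 4 to $\xi_z^R$ and $y_z^{-1}1_{U_z}A\xi_z^R$, omitting any $z$ with $y_z=0$. By (8) and (9), the diagonal entries are at least $1-C\theta$. Thus
$$c\delta^2\,\#Z'\le\sum_z\min\{1,y_z^2/2\}\le2H+C\theta\,\#Z'.$$
For small $c_0$ this gives $\#Z'\lesssim H/\delta^2$. ∎

## 5. Interaction estimates

Let $\beta_i$ be the indicator of $\bigcup_{x\in\Omega_i}\Gamma_x\cap\{u\le T_i\}$. Below level $T_i$, the rows of $\Phi_i$ and $M_i$ are supported in this set. A cone $\Gamma_x$ can meet it only if $x\in\Omega_i^*$.

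On $\Gamma_x$ we have $D(\cdot,z_i)\ge2\max\{u,j_i(x)\}-u-t_i-2\varepsilon$. Also $\langle\xi_{z_i},1_{\Gamma_x}\rangle\lesssim e^{t_i/2-j_i(x)}$. Integrating in $u$ and using Lemma 5(b), we get
$$\|W_i^{-1}\beta_i1_{\Gamma_x}\|^2\lesssim e^{2t_i-3j_i}1_{\Omega_i^*}(x),\qquad\|\Phi_i(1-\chi_i)1_{\Gamma_x}\|^2\lesssim e^{t_i-2j_i}1_{\Omega_i^*}(x).\tag{11}$$
Put
$$c_i(x)=e^{t(x)+t_i-2j_i}=e^{-\rho_i+2\sigma_i},\qquad I_i=\int_{\Omega_i^*\setminus S_i}c_i\,e^{-(j_i-t_i)}d\nu .$$
Then (11) gives
$$\|W_i^{-1}\beta_i(\Phi-\Phi_i)^*\|_2^2\lesssim I_i.\tag{12}$$

**Lemma 7.** *With $\tau=\sum_ie^{-D_i}$,*
$$\sum_iI_i\lesssim\nu(B)+\tau+o(1)\sum_ib_i,\tag{13}$$
$$\|\Phi_B^\downarrow Q\|_2^2\le o(1)\Big(\nu(B)+\sum_i(I_i+b_i)\Big).\tag{14}$$

*Proof.* Let $x\in B\cap\Omega_i^*$. If $\sigma_i\le1+\rho_i/4$, then $c_i\lesssim e^{-\rho_i/2}$. Otherwise $x\notin\Omega_i$, because $x$ is unclaimed, and so $\rho_i\ge T_i-t_i$. By (4) and (5), for every $r\ge0$,
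$$\sum_i\int_{B\cap\Omega_i^*\cap\{\rho_i\ge r\}}c_i\,d\nu\lesssim e^{-r/4}\nu(B)+o(1)\sum_ib_i.\tag{15}$$

Next let $x\in S_k\cap\Omega_i^*$ with $k\ne i$. There are two cases.

*Case $\sigma_i\le2+\rho_k$.* Here $c_i\lesssim e^{-\rho_i+2\rho_k}$ and $\rho_i\ge D_k-\rho_k-1$. Fix $x$ and the integer parts of $\rho_i$ and $j_i-t_i$. By (3), $t_i$ then lies in an interval of length $\lesssim1+\rho_k$, and each slab supplies at most one $i$. So the sum of the integrands over these $i$ is $\lesssim e^{-D_k+4\rho_k}$. By (6), its integral over $S_k$ is $\lesssim e^{-D_k}$.

*Case $\sigma_i>2+\rho_k$.* Here $\sigma_i\ge\max\{1,D_i-\rho_i\}$, so $c_i\le e^{-D_i}e^{-|\rho_i-D_i|}e^{4\sigma_i}$. By (5), all these points together contribute $\lesssim e^{-D_i}$ to $I_i$.

With (15) for $r=0$, this proves (13).

For (14), note that $Q=\Phi^*(\Phi A^{-1}Q)$ and $\|\Phi A^{-1}Q\|\le1$. Lemmas 3 and 5(c) give
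$$\|\Phi_B^\downarrow Q\|_2^2\le\|\Phi_B^\downarrow\Phi^*\|_2^2\lesssim\varepsilon\nu(B)+\varepsilon\sum_ib_i+\sum_i\|\Phi_B^\downarrow(1-\chi_i)\Phi_i^*\|_2^2 .$$
All kernels here are nonnegative. In the last sum, the points with $\rho_i>R_\varepsilon$ are covered by (11) and (15).

The remaining points form $\mathcal N_i=B\cap\Omega_i^*\cap\{\rho_i\le R_\varepsilon\}$. By Lemma 3(c) they contribute $\lesssim\varepsilon(1+\nu(\mathcal N_i))$, and $\nu(\mathcal N_i)\le e^{2R_\varepsilon}I_i$. If $\mathcal N_i$ is nonempty, one of two things happens:

- $\mathcal G_i$ was not claimed by bubble $i$, and then $\sqrt\varepsilon<\nu(\mathcal G_i)\le e^{2R_\varepsilon}I_i$.
- $\mathcal N_i\not\subset\Omega_i$, and then $b_i\ge e^{-R_\varepsilon}$.

In both cases $\varepsilon\le o(1)(I_i+b_i)$. This proves (14). ∎

Put $\nu_i=\nu(S_i)$, and define
$$\Delta_i=\nu_i^{1/q}-\mu_i,\qquad\mathcal E_i=I_i+b_i+\|Q(1-\mu_iA^{-1})u_i\|^2.$$
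The sharp inequality in Lemma 3(a) says that $\Delta_i\ge0$. The next lemma shows that the excited modes of a bubble gain at most this deficit, plus a small multiple of the interaction.

**Lemma 8.** $\|J_iQ\|_2^2\lesssim\delta\,\mathcal E_i$ *and* $\|J_iQ\|_2^2\le\Delta_i+o(1)\mathcal E_i$.

*Proof.* First,
$$\|p_i\Phi_i^\uparrow\|_2^2=\kappa\nu_i-\|\Phi_i^{\uparrow*}g_i\|^2\le\Delta_i+o(1).\tag{16}$$
Hence $\|J_i\|^2\le\Delta_i+o(1)$.

Test $J_i=p_iv_i\otimes\xi_{z_i}+p_iM_i$ on $\xi_{(a_i,t_i+6)}$. Lemma 5(b) gives $\|p_iv_i\|\lesssim\|J_i\|+o(1)$. The same bound follows for $\|p_iM_i\|$. Using Lemma 5(b) again,
$$\|p_iv_i\|+\|p_iM_iW_i\|\lesssim\|J_i\|+o(1).\tag{17}$$

Let $A_i=\Phi_i^*\Phi_i$ and
$$X=(A-A_i)A^{-1}Q=(\Phi-\Phi_i)^*\,\Phi A^{-1}Q.$$
Then $\|X\|\le3$ and $\|X^*u_i\|^2\le\mathcal E_i$. Split $M_i$ at level $T_i$. Using (12), (17) and Lemma 5,
$$\|M_iX\|_2^2\lesssim\mathcal E_i,\qquad\|p_iM_iX\|_2^2\lesssim(\|J_i\|^2+o(1))\mathcal E_i,\qquad\|\Phi_i^\downarrow X\|_2^2\le o(1)\mathcal E_i .$$
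Since $\sqrt{\mu_i}\,u_i=\langle v_i,g_i\rangle\xi_{z_i}+M_i^*g_i$, we also have $\|X^*\xi_{z_i}\|^2\lesssim\mathcal E_i$. Therefore $\|J_iX\|_2^2\lesssim(\|J_i\|^2+o(1))\mathcal E_i$.

Now $Q=X+A_iA^{-1}Q$ and $J_iA_i=J_iJ_i^*J_i$. So $\|J_iQ\|_2\le\|J_iX\|_2+\|J_i\|^2\|J_iQ\|_2$, and by (7),
$$\|J_iQ\|_2^2\le C_1(\|J_i\|^2+o(1))\,\mathcal E_i .$$
This gives the first claim. It also gives the second when $C_1\mathcal E_i\le1$.

If $C_1\mathcal E_i>1$, use Lemma 3(c) to get
$$\|\Phi_i^\downarrow Q\|_2\le\|\Phi_i^\downarrow X\|_2+\|\Phi_i^\downarrow\Phi_i^*\|_2\le o(1)\mathcal E_i^{1/2}.$$
Together with (16) and $\Delta_i\lesssim1$, this gives the second claim. ∎

## 6. The Gram matrix and the proof of Theorem 1

Let $G_{ik}=\langle\Phi^*g_i,\Phi^*g_k\rangle$ be the Gram matrix of the bubbles, and put $\Lambda=\|G-1\|_1$. The matrix $G$ is a compression of $\Phi\Phi^*$, so $\operatorname{Tr}(G-1)_+\le H$. Its diagonal entries are the $\mu_i$.

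By (7), the integral of $g_iV^{1/2}$ over the inner core is $\gtrsim e^{t_i/2}$. Since $g_i\ge0$ and $K>0$, it follows that
$$G_{ik}\gtrsim e^{-D_{ik}/2}.\tag{18}$$

**Lemma 9.** $\sum_i|\mu_i-1|+\sum_ib_i\lesssim\Lambda$ *and* $\tau\lesssim H+\delta^{1/4}\Lambda$.

*Proof.* The bound on the diagonal is immediate.

Map each bubble with $T_i<\infty$ to a Euclidean nearest neighbour in its slab. Points with the same nearest neighbour subtend angles of at least $60^\circ$ there, so this map has fibres of size $O(1)$. Its incidence matrix therefore has norm $O(1)$. Pairing that matrix with $G-1$ and using (18) gives $\sum b_i\lesssim\Lambda$.

For $\tau$ we may assume there are at least two bubbles. Choose $\pi(k)\ne k$ with $D_{k\pi(k)}=D_k$. Let $(e_i)$ be the standard basis, and put
$$y_i^2=\sum_{\pi(k)=i}G_{ik}^2,\qquad f_i=y_i^{-1}\sum_{\pi(k)=i}G_{ik}e_k\quad(y_i\neq0).$$
By (18), $\tau\lesssim\sum y_i^2$. The $f_i$ are orthonormal, so
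$$\sum y_i=\sum\langle e_i,(G-1)f_i\rangle\le\Lambda .$$
Let $C_2$ be large. The terms with $y_i^2\le C_2\sqrt\delta$ contribute $\lesssim\delta^{1/4}\Lambda$ to $\sum y_i^2$. For the others, (7) gives $y_i^2\lesssim\mu_i+y_i^2/\mu_i-1$. By Lemma 4 they contribute $\lesssim H$. ∎

Since $\sum\mu_iu_i\otimes u_i\le A$, we have
$$\sum\mu_i\|Q(1-A^{-1})u_i\|^2\le\operatorname{Tr}A(1-A^{-1})^2Q\le H.$$
Together with (13) and Lemma 9, this yields
$$\sum I_i\lesssim\nu(B)+H+\delta^{1/4}\Lambda,\qquad\sum\mathcal E_i\lesssim\nu(B)+H+\Lambda.\tag{19}$$

**Proposition 10.** *If $\delta$ is small, then $\Lambda\lesssim\mathcal L+\nu(B)$.*

*Proof.* Let $P=1_{[1,\infty)}(\Phi\Phi^*)$. Let $\mathbf g$ be the isometry $e_i\mapsto g_i$, and put $P_0=\mathbf g\mathbf g^*$ and $Y=\mathbf g^*(1-P)\mathbf g$. Since $\Phi\Phi^*\ge P$, we have $1-G\le Y$. Hence
$$\Lambda\le H+\operatorname{Tr}Y.$$
We estimate $\operatorname{Tr}(Y-Y^2)$ and $\operatorname{Tr}Y^2$ separately.

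Since $P\le\Phi Q\Phi^*$,
$$\operatorname{Tr}(Y-Y^2)=\|(1-P_0)P\mathbf g\|_2^2\le\|(1-P_0)\Phi Q\|_2^2=\sum\|J_iQ\|_2^2+\|\Phi_BQ\|_2^2.$$
By Lemma 8, Lemma 3(a) and (14), this is $\lesssim\nu(B)+\delta\sum\mathcal E_i$.

Next put $w_i=(1-e^{-1})^{-1/2}\xi_{z_i}^1$. These vectors have disjoint supports, and $\langle w_i,\xi_{z_i}\rangle=1$. Write
$$g_i=\Phi w_i-(\Phi-\Phi_i)w_i+(g_i-\Phi_iw_i).$$
By (12), the second term has squared norm $\lesssim I_i$. The third term is supported in $S_i$, and its norm is $\lesssim\sqrt\delta$ by (7) and Lemma 5(a). Thus $\mathbf g=\Phi\mathbf w+\mathbf h_1+\mathbf h_2$, where
$$\|\mathbf w\|\lesssim1,\qquad\|\mathbf h_1\|_2^2\lesssim\sum I_i,\qquad\|\mathbf h_2\|^2\lesssim\delta .$$
Insert this in the left factor of $Y$, and use $\Phi^*(1-P)=(1-Q)\Phi^*$. We obtain
$$\operatorname{Tr}Y^2\lesssim\sum\mu_i\|(1-Q)u_i\|^2+\sum I_i+\delta\operatorname{Tr}Y.$$

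Add the two estimates and absorb $\delta\operatorname{Tr}Y$. By (19), $\Lambda\lesssim\mathcal L+\nu(B)+\delta^{1/4}\Lambda$. The implied constant does not depend on $\delta$, so the last term can be absorbed too. ∎

**Proof of (1).** Fix $\delta=\delta(d)$ small enough for all the preceding statements. Propositions 6 and 10 and (19) give
$$\Xi:=\nu(B)+\Lambda+\sum\mathcal E_i\le C(d,\delta)\,\mathcal L .$$
By Lemma 8,
$$\|\Phi_iQ\|_2^2=\mu_i\|Qu_i\|^2+\|J_iQ\|_2^2\le\nu_i^{1/q}-\mu_i\|(1-Q)u_i\|^2+o(1)\mathcal E_i .$$
Convexity gives $r-r^q\le(q-1)(1-r)$ for $r\ge0$. Taking $r=\nu_i^{1/q}\ge\mu_i$, we get
$$\nu_i^{1/q}\le\nu_i+(q-1)|1-\mu_i|.$$
For the remainder, Lemma 3(a) and (14) give
$$\|\Phi_BQ\|_2^2\le\nu(B)-\int_B\|(1-Q)\xi_{\hat x}\|^2d\nu+o(1)\Xi .$$
Summing these bounds in (2) yields
$$N+\mathcal L\le\nu(\mathbb R^d)+o(1)\Xi\le\nu(\mathbb R^d)+\tfrac12\mathcal L$$
for $\varepsilon<\varepsilon_d$. Since $\mathcal L\ge H$, this proves (1) and Theorem 1. ∎

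## 7. Proof of Theorem 2

We again cut the Green function at the local length scale of $V$. To the resulting trace class operator we apply the majorization method that Hundertmark, Lieb and Thomas [11] and Hundertmark, Laptev and Weidl [10] developed in one dimension.

By monotone approximation, we may assume that $V$ vanishes outside a bounded set and lies between two positive constants on that set. Let $-k_1^2\le-k_2^2\le\cdots$ be the negative eigenvalues of $-\Delta-V$. Put
$$g_k(\sigma)=\frac{K_0(k\sqrt\sigma)}{2\pi}=\int_0^\infty e^{-t\sigma-k^2/(4t)}\frac{dt}{4\pi t}.$$
The Birman–Schwinger operator $B_k$ has kernel $V(x)^{1/2}g_k(|x-y|^2)V(y)^{1/2}$. Writing $\lambda_n$ for the $n$-th largest eigenvalue, we have $\lambda_n(B_{k_n})=1$.

**Step 1: regularization.** Let $0<\alpha<1$ and $h(x)=2\alpha^2/(V(x)\log2)$. Put
$$\sigma(x,y)=|x-y|^2+h(x)+h(y),$$
and let $T_k$ have kernel $V(x)^{1/2}g_k(\sigma(x,y))V(y)^{1/2}$.

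Convolution with $e^{-t|x|^2}$ is a nonnegative operator of norm $\pi/t$. In the integral representation, passing from $B_k$ to $T_k$ replaces $f$ by $e^{-th}f$. The triangle inequality therefore gives
$$\langle f,B_kf\rangle^{1/2}-\langle f,T_kf\rangle^{1/2}\le\Big(\int Vf^2\int_0^\infty\frac{(1-e^{-th})^2}{4t^2}\,dt\,dx\Big)^{1/2}=\alpha\|f\|.$$
Here we used $\int_0^\infty(1-e^{-th})^2t^{-2}dt=2h\log2$. Hence $\lambda_n(T_{k_n})\ge(1-\alpha)^2$.

**Step 2: normalization.** Let $M_\gamma=\sup_rr^{2\gamma}K_0(r)$ and
$$w(x)=V(x)\sup_{k>0}k^{2\gamma}g_k(2h(x))=\frac{M_\gamma}{2\pi}\Big(\frac{\log2}{4\alpha^2}\Big)^\gamma V(x)^{1+\gamma}.$$
Define
$$C_k(x,y)=\sqrt{w(x)w(y)}\ \frac{g_k(\sigma(x,y))}{\sqrt{g_k(2h(x))\,g_k(2h(y))}} .$$
This is a Gram kernel, so $C_k\ge0$ and $\operatorname{Tr}C_k=\int w$. Moreover $k^{2\gamma}T_k=\chi C_k\chi$ for a function $0\le\chi\le1$. Thus
$$(1-\alpha)^2k_n^{2\gamma}\le\lambda_n(C_{k_n}).\tag{20}$$

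**Step 3: monotonicity.** We claim that $\Sigma_n(k)=\sum_{j\le n}\lambda_j(C_k)$ is nonincreasing in $k$.

For $k'>k$, the function $\sigma\mapsto K_0(k'\sqrt\sigma)/K_0(k\sqrt\sigma)$ is the Laplace transform of a probability measure. That measure is the law of the time at which planar Brownian motion with generator $\Delta$, started at radius $k'$, first reaches radius $k$ [12].

Each kernel $e^{-t\sigma(x,y)}$ is positive semidefinite. So $C_{k'}$ is the entrywise product $\Theta\circ C_k$, where $\Theta(x,y)=\langle\vartheta_x,\vartheta_y\rangle$ for unit vectors $\vartheta_x$.

The map $Jf(x)=f(x)\vartheta_x$ is an isometry, and $\Theta\circ P=J^*(P\otimes1)J$. If $P$ is a projection of rank $n$, it follows that $0\le\Theta\circ P\le1$ and $\operatorname{Tr}(\Theta\circ P)=n$. Hence
$$\operatorname{Tr}PC_{k'}=\operatorname{Tr}(\Theta\circ P)C_k\le\Sigma_n(k),$$
which proves the claim.

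**Step 4: summation.** Since $k_n$ is nonincreasing, induction on $n$ gives
$$\sum_{j\le n}\lambda_j(C_{k_j})\le\Sigma_n(k_n)\le\int w .$$
Combining this with (20) and choosing $\alpha=\gamma/(1+\gamma)$ proves the stated bound.

Finally, $K_0(r)\le\log(1/r)+C$ for $r\le1$, and $K_0$ decays exponentially. So $M_\gamma\le(1+O(\gamma))/(2e\gamma)$, and
$$L_{\gamma,2}\le\frac1{4\pi e}\Big(\frac1\gamma+2\log\frac1\gamma+O(1)\Big).$$
The matching leading term from below follows from $L_{\gamma,2}\ge L^{(1)}_{\gamma,2}$ and Baur's expansion. ∎
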